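\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Lower Bounds for the $L^p$ Discrepancy of Discs and Spherical Caps by Means of an Area Identity on the Light Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Beck and Montgomery, any $N$ points on the two-dimensional sphere or torus have $L^2$ discrepancy at least $cN^{1/4}$ with respect to caps or discs. Their proofs rest on Parseval's identity and do not apply to $L^p$ averages with $p<2$. We show that for $4/3\le p<2$ every $N$-point set has $L^p$ discrepancy at least $cN^{1/4}(\log N)^{1-2/p}$. This matches the known upper bound up to a factor of at most $\sqrt{\log N}$. A Fourier representation first turns the discrepancy into a solution of the wave equation. The main step is then an exact formula for the $L^2$ norm of the signed area enclosed by the angular partial sums of a wave. It yields, by a short elementary argument, the $L^4$ square function estimate for the cone in $\R^3$ with the factor $R^\varepsilon$ of Guth, Wang, and Zhang replaced by $(\log R)^{1/4}$, which is best possible.
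\end{abstract}

\section{Introduction}

\subsection{Mean discrepancy and main results}

Discrepancy theory asks how well a diffuse probability measure can be approximated by $N$ equal point masses, when the error is tested on a family of sets. The answer limits the accuracy of equal-weight quadrature rules and of halftoning schemes. We consider the two classical families of round test sets in dimension two.

For a set $P$ of $N$ points on the torus $\mathbb T^2=\R^2/\mathbb Z^2$, with repetitions allowed, the $L^p$ \emph{disc discrepancy} is
\[
 \cD_p(P):=\Big(\int_0^{1/2}\!\!\int_{\mathbb T^2}\big|\#(P\cap B(x,r))-N\pi r^2\big|^p\dd x\dd r\Big)^{1/p}.
\]
For $N$ points on the sphere $\mathbb S^2$, with normalized surface measure $\sigma$, the $L^p$ \emph{spherical cap discrepancy} is
\[
 \cD_p(P):=\Big(\int_{-1}^{1}\int_{\mathbb S^2}\Big|\#\{y\in P: y\cdot z>h\}-N\,\frac{1-h}2\Big|^p\dd\sigma(z)\dd h\Big)^{1/p}.
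\]
For $2\le p<\infty$ the least possible value of $\cD_p$ has order $N^{1/4}$ in both settings. Following the work of Schmidt \cite{Sch69}, the lower bound was proved by Beck \cite{Be84,Be87} and Montgomery \cite{Mon}; a recent proof on the sphere is given in \cite{BB}. The upper bound $\cD_p(P)\le C_pN^{1/4}$ is achieved by stratified random sampling for every finite $p$, see \cite{BCCGT,Skr}.

Below $p=2$ the upper bound remains valid, but a lower bound has to exclude that the mean square is carried by a small proportion of the test sets. Such concentration does occur for other families. For half-planes the $L^2$ discrepancy also has order $N^{1/4}$, and yet the $L^1$ discrepancy can be as small as $(\log N)^2$, see \cite{BC}. Our main result says that for discs and caps at most a small power of the logarithm can be gained, down to $p=4/3$.

\begin{theorem}[Lower bound for the $L^p$ discrepancy]\label{thm:main}
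There is an absolute constant $c>0$ such that every set $P$ of $N\ge2$ points on $\mathbb T^2$ or on $\mathbb S^2$ satisfies
\[
 \cD_p(P)\ge c\,N^{1/4}(\log N)^{1-2/p},\qquad \tfrac43\le p\le2 .
\]
\end{theorem}

No separation of the points is assumed. Since $\cD_{4/3}^2\le\cD_1\cD_2$ by H\"older's inequality, we also obtain a dichotomy for $p=1$, of the kind proved for boxes in \cite{ABL}.

\begin{corollary}\label{cor:L1}
Every such set satisfies $\cD_1(P)\,\cD_2(P)\ge c^2N^{1/2}/\log N$. In particular, if $\cD_2(P)\le CN^{1/4}$, then $\cD_1(P)\ge (c^2/C)\,N^{1/4}/\log N$.
\end{corollary}

The proof treats the radius as a time variable. Up to an Abel transform, the discrepancy then solves the wave equation, and we need to limit the concentration of a wave in space-time. The tool for this is a square function estimate. For $0<\delta\le1/2$ and integers $j$ with $|j\delta|\le1$, let
\begin{equation}\label{eq:sectors}
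 \Gamma_j:=\big\{(\zeta,\omega)\in\R^2\times\R:\ \tfrac14\le|\zeta|\le4,\ \ |\arg\zeta-j\delta|\le\delta,\ \ \big|\omega-|\zeta|\big|\le\delta^2\big\}.
\end{equation}

\begin{theorem}[Square function estimate with optimal loss]\label{thm:square}
If the functions $u_j\in L^4(\R^3)$ have Fourier transforms supported in $\Gamma_j$, then
\begin{equation}\label{eq:square}
 \Big\|\sum_ju_j\Big\|_4\le C\Big(\log\frac1\delta\Big)^{1/4}\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_4
\end{equation}
with an absolute constant $C$. The order of growth $(\log\frac1\delta)^{1/4}$ cannot be reduced.
\end{theorem}

The idea behind Theorem \ref{thm:square} is the following. At each point of $\R^3$, the partial sums $\sum_{i\le j}u_i$ form a polygon in the complex plane. When the squared $L^2$ norm of its signed area is expanded, all nontrivial additive quadruples on the cone cancel in pairs, because their directions interlace. Only the off-diagonal part of the square function remains.

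\subsection{Relation to other work}

Square function estimates for the cone were studied by Mockenhaupt \cite{Moc}. Mockenhaupt, Seeger, and Sogge \cite{MSS} connected them with Sogge's local smoothing conjecture \cite{Sog}. Guth, Wang, and Zhang \cite{GWZ} proved \eqref{eq:square} with the constant $C_\varepsilon\delta^{-\varepsilon}$, by induction on scales, and thereby settled that conjecture in $2+1$ dimensions. Theirs is the closest earlier result known to us. Used in place of Theorem \ref{thm:square}, it would give only $c_\varepsilon N^{1/4-\varepsilon}$ in Theorem \ref{thm:main}. Our proof does not use their theorem.

Several ingredients are borrowed. The analysis of $L^4$ norms through additive quadruples goes back to Fefferman \cite{Fef} and C\'ordoba \cite{Cor}. The passage from bilinear to linear estimates is the Whitney decomposition of Tao, Vargas, and Vega \cite{TVV}. The bound for the square function in terms of the initial datum is of the type found in \cite{MSS}, and we prove it by the overlap argument of \cite{GWZ}. The interlacing property is an elementary instance of the Chebyshev--Markov separation phenomenon \cite{KS}. Quartic expressions with a sign weight also occur, in physical space, in bilinear virial identities \cite{PV}.

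For axis-parallel boxes in the plane, the extension of the $L^2$ lower bound to smaller exponents is due to Schmidt \cite{Sch77} for $p>1$ and to Hal\'asz \cite{Hal} for $p=1$. Their arguments rely on the product structure of boxes.

\subsection{Structure of the paper}

Section \ref{sec:prelim} reduces the torus and the sphere to one planar statement and contains two elementary estimates. Section \ref{sec:wave} shows that the discrepancy controls the waves generated by the point set. In Section \ref{sec:area}, which can be read independently, we prove the area identity and Theorem \ref{thm:square}. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:lower}. Appendix \ref{app} proves the bound for the square function in terms of the initial datum.

\section{Preliminary observations}\label{sec:prelim}

\subsection{Notation}

We use the Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi\ii x\cdot\xi}\dd x$ and call its support the \emph{spectrum} of $f$. The operator with Fourier multiplier $m$ is written $T_m$. The half-wave propagator $U(t)$ on $\R^2$ has the multiplier $e^{2\pi\ii t|\zeta|}$. For a function $\varphi$ on $\R^2$ we set $\varphi_R(x):=R^2\varphi(Rx)$, and we abbreviate $B_r:=B(0,r)$. A radial function and its profile are denoted by the same letter. The constants implicit in $\lesssim$ and $\approx$ do not depend on $N$, $R$, $\delta$, $p$, or on the points.

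\subsection{A common planar setting}

Fix a bounded integrable function $\rho\ge0$ on $\R^2$ which is continuous and positive on $B_2$; constants may depend on $\rho$. We consider signed measures
\begin{equation}\label{eq:nu}
 \nu=\sum_{i=1}^n\delta_{y_i}-N\rho\dd x,\qquad n\le N\int\rho,
\end{equation}
so that $|\nu|(\R^2)\lesssim N$, and we put
\[
 D(x,r):=\nu(B(x,r)),\qquad \|D\|_p:=\Big(\int_{B_4}\int_0^{1/2}|D(x,r)|^p\,r\dd r\dd x\Big)^{1/p}.
\]

\begin{theorem}[Planar version]\label{thm:planar}
For $N\ge2$ and $4/3\le p\le2$ we have $\|D\|_p\gtrsim N^{1/4}(\log N)^{1-2/p}$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{thm:main}]
\emph{1. The torus.} Extend $P$ periodically, keep the points in $[-10,10)^2$, and let $\rho$ be the indicator function of this square. Then $\|D\|_p\lesssim\cD_p(P)$.

\emph{2. The sphere.} After a rotation, the north pole does not belong to $P$. Stereographic projection from it carries $\sigma$ to the density $\rho(x)=\pi^{-1}(1+|x|^2)^{-2}$. With $a:=|x|^2-r^2$, the disc $B(x,r)$ corresponds to the cap with parameters
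\[
 (z,h)=\frac{(2x,\,a-1,\,a+1)}{|(2x,\,a-1)|}\in\mathbb S^2\times\R .
\]
The numerator ranges in an affine hyperplane of $\R^4$ that misses the origin. Hence $(x,a)\mapsto(z,h)$ is an injective local diffeomorphism wherever the denominator is nonzero. For $|x|\le4$ and $0\le r\le1/2$ the denominator equals $((1+a)^2+4r^2)^{1/2}\ge3/4$. By compactness, $\mathrm d\sigma(z)\dd h\approx\mathrm dx\dd a=2r\dd x\dd r$ on this region. Again $\|D\|_p\lesssim\cD_p(P)$.
\end{proof}

\subsection{Smoothing at fine and at coarse scales}

Fix a real radial Schwartz function $\varphi$ with $\widehat\varphi(\zeta)=1$ for $|\zeta|\le1$ and $\widehat\varphi(\zeta)=0$ for $|\zeta|\ge2$. At a scale somewhat below the mean spacing, the gaps between the points are visible.

\begin{lemma}[Fine scales]\label{lem:fine}
There is a constant $M\ge1$ such that $\|\varphi_R*\nu\|_{L^1(B_1)}\gtrsim N$ whenever $R\ge M\sqrt N$.
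\end{lemma}

\begin{proof}
Let $X:=B_1\setminus\bigcup_iB(y_i,\sqrt M/R)$. The area removed is $O(1/M)$. Since $\varphi_R*\rho\to\rho$ uniformly on $B_1$ as $R\to\infty$, there is $c>0$ such that $\int_X\varphi_R*\rho\ge c$ for all large $M$. Therefore
\[
 \int_X|\varphi_R*\nu|\ge cN-n\int_{|x|\ge\sqrt M}|\varphi|\ge\frac c2N
\]
if $M$ is large enough.
\end{proof}

If $G$ is a radial Schwartz function, then $G(|x-y|)=-\int_{|x-y|}^\infty G'(r)\dd r$. Fubini's theorem gives
\begin{equation}\label{eq:layer}
 G*\nu(x)=-\int_0^\infty G'(r)D(x,r)\dd r .
\end{equation}

\begin{lemma}[Coarse scales]\label{lem:coarse}
For $R\ge1$ and $1\le p\le2$ we have $\|\varphi_R*\nu\|_{L^1(B_1)}\lesssim R^4\|D\|_p+NR^{-20}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:layer} to $G=\varphi_R$. For $r\le1/2$ use $|G'(r)|\lesssim R^4r$ and H\"older's inequality. For $r>1/2$ use $|D|\lesssim N$ and the rapid decay of $\varphi'$.
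\end{proof}

\section{Fourier representation and the wave equation}\label{sec:wave}

The function $\widehat\varphi(\zeta)-\widehat\varphi(2\zeta)$ is a sum of sixteen smooth functions $\chi$, each supported in a rotated copy of the sector $\{\frac12\le|\zeta|\le2,\ |\arg\zeta|\le\frac14\}$. Define $f_{R,\chi}\in L^2(\R^2)$ by $\widehat{f_{R,\chi}}(\zeta):=\chi(\zeta/R)\widehat\nu(\zeta)$, so that
\begin{equation}\label{eq:LP}
 \varphi_R*\nu-\varphi_{R/2}*\nu=\sum_\chi f_{R,\chi}.
\end{equation}

\begin{proposition}[The discrepancy controls the wave]\label{prop:wave}
Let $R\ge100$, $1\le p\le2$, and $u(\cdot,t):=U(t)f_{R,\chi}$. Then
\[
 \|u\|_{L^p(B_2\times[1/8,1/4])}\lesssim R^{3/2}\|D\|_p+NR^{-20}.
\]
\end{proposition}

\begin{proof}
\emph{1. Representation formula.} For $v>0$, the fundamental solution $E_v(x):=(2\pi)^{-1}(v^2-|x|^2)_+^{-1/2}$ of the wave equation has the Fourier transform $\sin(2\pi v|\zeta|)/(2\pi|\zeta|)$. Choose an even function $\gamma\ge0$ in $C_c^\infty(-\frac1{10},\frac1{10})$ with integral one. Then $\widehat\gamma>0$ on $[-2,2]$. For $t\in[\frac18,\frac14]$ set
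\begin{equation}\label{eq:G}
 G_t:=\int R\gamma(Rv)E_{t-v}\dd v,\qquad w(\cdot,t):=G_t*\nu .
\end{equation}
The function $G_t$ is smooth, radial, and supported in $\{|x|\le t+1/R\}\subset B_{1/2}$. Taking Fourier transforms in $x$, we find
\[
 (\partial_t+2\pi\ii|\zeta|)\,\widehat w(\zeta,t)=\widehat\gamma(|\zeta|/R)\,e^{2\pi\ii t|\zeta|}\,\widehat\nu(\zeta).
\]
Let $k$ and $\tilde k$ be the Schwartz functions with Fourier transforms $\chi(\zeta)/\widehat\gamma(|\zeta|)$ and $2\pi\ii|\zeta|\chi(\zeta)/\widehat\gamma(|\zeta|)$. Then, with convolutions in $x$,
\begin{equation}\label{eq:rep}
 u=k_R*\partial_tw+R\,\tilde k_R*w .
\end{equation}

\emph{2. Kernel bound.} We claim that
\begin{equation}\label{eq:kernel}
 |\partial_rG_t(r)|+R^{-1}|\partial_t\partial_rG_t(r)|\lesssim r\,R^{3/2}(1+R|t-r|)^{-3/2}.
\end{equation}
For $r\le1/16$, the function $G_t(r)$ is smooth in $(t,r^2)$ uniformly in $R$. So the left-hand side is $O(r)$, while the right-hand side is $\approx r$. For $1/16\le r\le t-2/R$, differentiating $E_{t-v}$ in \eqref{eq:G} shows that derivatives of order $m$ are $O((t-r)^{-m-1/2})$. For $r\ge t-2/R$ we write
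\[
 G_t(r)=\frac1{2\pi}\int_0^\infty R\gamma(R(t-r-a))\,a^{-1/2}(2r+a)^{-1/2}\dd a .
\]
Only $a\le3/R$ contributes, so derivatives of order $m$ are $O(R^{m+1/2})$, and they vanish for $r>t+1/R$. This proves \eqref{eq:kernel}.

\emph{3. Conclusion.} The function $R^{3/2}(1+R|t|)^{-3/2}$ has integral $O(R^{1/2})$. By \eqref{eq:layer}, \eqref{eq:kernel}, Young's inequality in $t$, and $r^p\le r$,
\[
 \big\|\,R|w|+|\partial_tw|\,\big\|_{L^p(B_4\times[1/8,1/4])}\lesssim R^{3/2}\|D\|_p .
\]
Moreover, $R|w|+|\partial_tw|\lesssim NR^{3/2}$ for all $x$. In \eqref{eq:rep}, we estimate the contribution of $B_4$ by Young's inequality in $x$. On $B_2$, the contribution of the complement of $B_4$ is $O(NR^{-20})$, by the decay of $k$ and $\tilde k$.
\end{proof}

\section{The area identity on the cone}\label{sec:area}

We now prove Theorem \ref{thm:square}. Let $K$ be a large absolute integer constant. By the triangle inequality we may assume that all indices $j$ lie in one residue class modulo $K$, and we do so throughout this section. We may also assume $K\delta\le1/10$, since otherwise there are only boundedly many indices.

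\subsection{Interlacing of additive quadruples}

Let $q(\zeta,\omega):=|\zeta|^2-\omega^2$. Take two points $\xi=(\zeta,\omega)$ and $\xi'=(\zeta',\omega')$ of $\bigcup_j\Gamma_j$, and put $\alpha:=\arg\zeta$, $\alpha':=\arg\zeta'$. Then both $q(\xi-\xi')$ and $-q(\xi+\xi')$ are of the form
\begin{equation}\label{eq:q}
 2|\zeta||\zeta'|\big(1-\cos(\alpha-\alpha')\big)+O(\delta^2),
\end{equation}
where the first term is $\approx(\alpha-\alpha')^2$. The constants here do not depend on $K$.

We say that two pairs of integers $(i,k)$ and $(j,l)$ \emph{interlace} if the four integers are distinct and exactly one of $j,l$ lies between $i$ and $k$.

\begin{lemma}[Interlacing]\label{lem:interlace}
If $\Gamma_i+\Gamma_k$ meets $\Gamma_j+\Gamma_l$, then either $(j,l)$ is a permutation of $(i,k)$, or the two pairs interlace.
\end{lemma}

\begin{proof}
Let $\xi^1+\xi^2=\xi^3+\xi^4$, where the four points belong to $\Gamma_i,\Gamma_k,\Gamma_j,\Gamma_l$, respectively.

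\emph{1. The pairs share an index.} Say $i=j$. By \eqref{eq:q}, we have $q(\xi^4-\xi^2)=q(\xi^1-\xi^3)=O(\delta^2)$. If $k\ne l$, then $|k-l|\ge K$, and \eqref{eq:q} gives $q(\xi^4-\xi^2)\gtrsim K^2\delta^2$. For large $K$ this is impossible, so $k=l$.

\emph{2. The pairs share no index.} Suppose that they do not interlace. Then one pair spans an interval containing no member of the other. By symmetry we may assume $i\le k$ and $j,l\notin[i,k]$. Write
\[
 [(i-K/2)\delta,\,(k+K/2)\delta]=[\alpha_0-\beta,\,\alpha_0+\beta],
\]
and consider the linear form $\ell(\zeta,\omega):=\zeta\cdot(\cos\alpha_0,\sin\alpha_0)-\omega\cos\beta$. At a point of any of the four sectors, with $\vartheta:=|\arg\zeta-\alpha_0|$,
\[
 \ell(\zeta,\omega)=|\zeta|(\cos\vartheta-\cos\beta)+O(\delta^2)
 =2|\zeta|\sin\frac{\beta+\vartheta}2\,\sin\frac{\beta-\vartheta}2+O(\delta^2).
\]
Here $K\delta/2\le\beta+\vartheta\le4$. Furthermore, $\beta-\vartheta\ge(K/2-1)\delta$ on $\Gamma_i\cup\Gamma_k$, and $\beta-\vartheta\le-(K/2-1)\delta$ on $\Gamma_j\cup\Gamma_l$. The main term therefore has modulus $\gtrsim K^2\delta^2$ and determines the sign of $\ell$. We conclude that $\ell(\xi^1+\xi^2)>0>\ell(\xi^3+\xi^4)$, a contradiction.
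\end{proof}

\subsection{The signed area and its norm}

\begin{definition}[Signed area]
For a set $I$ of indices, let
\[
 u_I:=\sum_{j\in I}u_j,\qquad S_I:=\Big(\sum_{j\in I}|u_j|^2\Big)^{1/2},\qquad
 \cA_I:=\sum_{i,j\in I}\sgn(i-j)\,u_i\overline{u_j},
\]
where $\sgn0=0$. We omit the subscript when $I$ consists of all indices.
\end{definition}

The function $\cA_I$ is purely imaginary. It equals $4\ii$ times the signed area of the closed polygon whose vertices are $0$ and the successive partial sums of $(u_j)_{j\in I}$.

\begin{proposition}[Area identity]\label{prop:area}
For every set $I$ of indices,
\[
 \int_{\R^3}|\cA_I|^2=\sum_{i,k\in I,\ i\ne k}\ \int_{\R^3}|u_i|^2|u_k|^2 .
\]
In particular, $\|\cA_I\|_2\le\|S_I\|_4^2$.
\end{proposition}

\begin{proof}
Since $|\cA_I|^2=-\cA_I^2$, we have
\begin{equation}\label{eq:expand}
 \int|\cA_I|^2=-\sum_{i,j,k,l\in I}\sgn(i-j)\sgn(k-l)\int u_iu_k\overline{u_ju_l}.
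\end{equation}
The functions $u_iu_k$ and $u_ju_l$ belong to $L^2$, with spectra in $\Gamma_i+\Gamma_k$ and $\Gamma_j+\Gamma_l$. By Plancherel's theorem, only the quadruples described in Lemma \ref{lem:interlace} contribute.

If $(i,k)$ and $(j,l)$ interlace, then
\[
 \big[\sgn(i-j)\sgn(k-j)\big]\cdot\big[\sgn(i-l)\sgn(k-l)\big]=-1,
\]
because exactly one of the two brackets is negative. Equivalently,
\[
 \sgn(i-j)\sgn(k-l)=-\sgn(i-l)\sgn(k-j).
\]
Thus exchanging $j$ and $l$ reverses the sign of the coefficient in \eqref{eq:expand}, while it preserves the integral and the interlacing. All these terms cancel in pairs.

The terms with $(j,l)=(i,k)$ have coefficient zero. What remains are the terms with $(j,l)=(k,i)$ and $i\ne k$, each of which contributes $\int|u_i|^2|u_k|^2$.
\end{proof}

\begin{corollary}[Bilinear estimate without loss]\label{cor:bilinear}
If $\max I<\min I'$, then
\[
 \|u_Iu_{I'}\|_2\le3\,\|S_{I\cup I'}\|_4^2 .
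\]
\end{corollary}

\begin{proof}
We have $\cA_{I\cup I'}-\cA_I-\cA_{I'}=2\ii\operatorname{Im}(u_{I'}\overline{u_I})$. Proposition \ref{prop:area} therefore gives $\|\operatorname{Im}(u_{I'}\overline{u_I})\|_2\le\frac32\|S_{I\cup I'}\|_4^2$. Multiplying $u_j$ by $\ii$ for all $j\in I'$ gives the same bound for the real part.
\end{proof}

\subsection{The linear estimate and its optimality}

\begin{proof}[Proof of \eqref{eq:square}]
We use the decomposition of \cite{TVV}. For dyadic intervals of integers, write $I\sim I'$ if they have the same length, $I$ lies to the left of $I'$, and they are not adjacent although their parents are. Every pair of indices $i<k$ belongs to exactly one such product $I\times I'$. Hence
\[
 u^2=\sum_ju_j^2+2\sum_{I\sim I'}u_Iu_{I'} .
\]
Let $I\sim I'$ have length $2^m$, and let $(\zeta,\omega)$ be in the spectrum of $u_Iu_{I'}$. By \eqref{eq:q} and the separation of the indices, $-q(\zeta,\omega)\approx4^m\delta^2$. Also, $\arg\zeta$ lies within $O(2^m\delta)$ of $\delta I$. Thus $(\zeta,\omega)$ determines first $m$, and then $I$ and $I'$, up to boundedly many choices. Plancherel's theorem and Corollary \ref{cor:bilinear} give
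\[
 \|u\|_4^4\lesssim\|S\|_4^4+\sum_{I\sim I'}\|u_Iu_{I'}\|_2^2\lesssim\|S\|_4^4+\sum_{I\sim I'}\|S_{I\cup I'}\|_4^4 .
\]
For fixed $m$, each index belongs to boundedly many sets $I\cup I'$, so the corresponding terms $S_{I\cup I'}^4$ have sum $\lesssim S^4$ pointwise. There are $O(\log\frac1\delta)$ values of $m$.
\end{proof}

The following example completes the proof of Theorem \ref{thm:square}.

\begin{example}[A focusing wave]
Let $\widehat{u_j}$ be the indicator function of $\Gamma_j$, whose volume is $\approx\delta^3$. For dyadic $s\in[2K\delta,1/2]$ there are $\approx s\delta^{-2}$ pairs with $s\le|i-k|\delta<2s$. They contribute a mass $\approx s\delta^4$ to the nonnegative function $\widehat u*\widehat u$. This mass lies in the region $\{\omega\approx1,\ -q\approx s^2\}$, which has volume $\lesssim s^2$. By the Cauchy--Schwarz inequality, the integral of $(\widehat u*\widehat u)^2$ over this region is $\gtrsim\delta^8$. The regions overlap boundedly, so
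\[
 \|u\|_4^4\gtrsim\delta^8\log\frac1\delta\qquad\text{as }\delta\to0 .
\]

To estimate the square function, put $v_j:=(\cos j\delta,\sin j\delta)$. On $\Gamma_j$ we have $|\zeta\cdot v_j^\perp|\lesssim\delta$ and $|\omega-\zeta\cdot v_j|\lesssim\delta^2$. Let $n:=|i-k|\ge1$. The difference $(\zeta,\omega)$ of two points of $\Gamma_i\cap(\xi-\Gamma_k)$ satisfies
\[
 |\zeta\cdot(v_i-v_k)^\perp|\lesssim\delta,\qquad|\zeta\cdot(v_i-v_k)|\lesssim\delta^2,\qquad|\omega-\zeta\cdot v_i|\lesssim\delta^2 .
\]
Since $|v_i-v_k|\approx n\delta$, this intersection has volume $\lesssim\delta^3n^{-2}$. Bounding the squared $L^2$ norm of $\widehat{u_i}*\widehat{u_k}$ by the product of its $L^1$ and $L^\infty$ norms, we get $\|u_iu_k\|_2^2\lesssim\delta^9(1+|i-k|)^{-2}$, also for $i=k$. Summation over $i$ and $k$ yields $\|S\|_4^4\lesssim\delta^8$.
\end{example}

\section{Lower bound for the discrepancy}\label{sec:lower}

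\subsection{Space-time bounds for waves}

Let $\Sigma:=\{\frac14\le|\zeta|\le4,\ |\arg\zeta|\le\frac12\}$, let $R\ge100$, and put $\delta:=R^{-1/2}$. Choose $\psi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\psi(\cdot-j)=1$. Choose also a Schwartz function $a$ on $\R$ with spectrum in $[-1,1]$ and $|a|\ge1$ on $[0,1]$. For a Schwartz function $g$ with spectrum in $\Sigma$, define
\begin{equation}\label{eq:pieces}
 \widehat{g_j}(\zeta):=\psi(\delta^{-1}\arg\zeta-j)\,\widehat g(\zeta),\qquad u_j(x,t):=a(t/R)\,U(t)g_j(x).
\end{equation}
Then $u_j$ has spectrum in $\Gamma_j$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}[Square function and initial datum]\label{lem:kakeya}
The functions \eqref{eq:pieces} satisfy
\[
 \Big\|\sum_j|u_j|^2\Big\|_{L^2(\R^3)}^2\lesssim R\log R\,\|g\|_4^4 .
\]
\end{lemma}

\begin{proposition}[Local smoothing with logarithmic loss]\label{prop:smoothing}
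Let $\tilde\chi$ be a fixed smooth function supported in a rotated copy of $\Sigma$. For $R\ge100$ and $2\le p'\le4$,
\[
 \big\|U(t)T_{\tilde\chi(\cdot/R)}g\big\|_{L^{p'}(\R^2\times[0,1])}\lesssim(\log R)^{1-2/p'}\|g\|_{p'} .
\]
\end{proposition}

\begin{proof}
For $g$ as in \eqref{eq:pieces}, Theorem \ref{thm:square} and Lemma \ref{lem:kakeya} give
\[
 \int_0^R\|U(t)g\|_4^4\dd t\le\Big\|\sum_ju_j\Big\|_4^4\lesssim R(\log R)^2\|g\|_4^4 .
\]
Since $T_{\tilde\chi}$ is bounded on $L^4$, the case $p'=4$ follows by rotation, scaling, and density. The case $p'=2$ is Plancherel's theorem. The Riesz--Thorin theorem gives the remaining cases.
\end{proof}

\subsection{Proof of the planar theorem}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
\emph{1. Bounded $N$.} If $N\le N_0$, there is $r_0=r_0(N_0)\in(0,1/2)$ such that $B(x,r_0)$ contains no point $y_i$ for at least half of the centers $x\in B_1$. For these centers $|D(x,r)|\gtrsim r^2$ when $r\le r_0$, so $\|D\|_p$ is bounded below. We may therefore assume that $N$ is large.

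\emph{2. One frequency block.} Let $R\ge100$ and $f:=f_{R,\chi}$. We claim that
\begin{equation}\label{eq:block}
 \|f\|_{L^1(B_1)}\lesssim(\log R)^{2/p-1}R^{3/2}\|D\|_p+NR^{-19}.
\end{equation}
Choose $g$ supported in $B_1$ with $|g|\le1$ and $\int f\overline g=\|f\|_{L^1(B_1)}$. Choose $\tilde\chi$ as in Proposition \ref{prop:smoothing}, equal to one on the support of $\chi$. Put $u:=U(t)f$ and $H:=U(t)T_{\tilde\chi(\cdot/R)}g$. As $U(t)$ is unitary,
\[
 \frac18\,\|f\|_{L^1(B_1)}=\int_{1/8}^{1/4}\!\int_{\R^2}u\overline H\dd x\dd t .
\]
For $|x|\ge2$, $y\in B_1$, and $t\le1/4$, the phase $(x-y)\cdot\zeta+t|\zeta|$ has gradient of size $\gtrsim|x|$. Integration by parts gives $|H(x,t)|\lesssim(R|x|)^{-30}$ there. Since $|u|\lesssim NR^2$, the region $|x|\ge2$ contributes $O(NR^{-28})$. On $B_2$ we apply H\"older's inequality, Proposition \ref{prop:wave}, and Proposition \ref{prop:smoothing} with the conjugate exponent $p'\in[2,4]$. Because $1-2/p'=2/p-1$, this proves \eqref{eq:block}.

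\emph{3. Summation.} Let $R_0\in[N^{1/10},2N^{1/10})$ and $R_1\in[M\sqrt N,2M\sqrt N)$ be powers of two. By \eqref{eq:LP},
\[
 \varphi_{R_1}*\nu=\varphi_{R_0}*\nu+\sum_{R_0<R\le R_1}\ \sum_\chi f_{R,\chi},
\]
where $R$ runs through powers of two. Lemmas \ref{lem:fine} and \ref{lem:coarse}, together with \eqref{eq:block}, yield
\[
 N\lesssim\big(R_0^4+R_1^{3/2}(\log R_1)^{2/p-1}\big)\|D\|_p+NR_0^{-19}
 \lesssim N^{3/4}(\log N)^{2/p-1}\|D\|_p+1 .
\]
For large $N$ the last term is absorbed by the left-hand side, and the theorem follows.
\end{proof}

\section{Conclusion}

For $4/3\le p<2$, the least $L^p$ discrepancy of $N$ points with respect to discs or spherical caps lies between $cN^{1/4}(\log N)^{1-2/p}$ and $CN^{1/4}$. The loss is only logarithmic because the area identity is exact. In the fourth power of the space-time norm, one logarithm comes from Theorem \ref{thm:square} and one from Lemma \ref{lem:kakeya}.

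Although Theorem \ref{thm:square} is optimal, we have not determined the exact power of the logarithm for the discrepancy. For $p<4/3$ the duality argument would require exponents $p'>4$, and there we obtain only what follows from Corollary \ref{cor:L1}. The method is two-dimensional, since it uses the ordering of the directions along the circle.

\appendix

\section{The square function of a wave}\label{app}

We prove Lemma \ref{lem:kakeya}. The method is that of \cite{MSS,GWZ}; we include the details to keep track of the power of the logarithm.

\subsection{Rectangles and weights}

Let $c_0>0$ be a small absolute constant. We may assume $\delta\le c_0$, since for bounded $R$ the lemma follows from Young's inequality. Consider the dyadic intervals $I$ of integers which contain an index with $|j\delta|\le1$ and whose \emph{scale} $s:=\delta\cdot\#I$ is at most $c_0$. There are $O(\log R)$ scales. The $O(1)$ intervals of the largest scale are called \emph{maximal}. The parent of $I$ is denoted by $I^+$, and we identify $j$ with $\{j\}$.

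Put $v_j:=(\cos j\delta,\sin j\delta)$ and $v_I:=v_{\min I}$, and define
\[
 |x|_I:=\Big|\Big(\frac{x\cdot v_I}{Rs^2},\frac{x\cdot v_I^\perp}{Rs}\Big)\Big|,\qquad
 [\zeta]_I:=\big|\big(Rs^2\,\zeta\cdot v_I,\ Rs\,\zeta\cdot v_I^\perp\big)\big|,\qquad
 w_I^{m}(x):=\frac{(1+|x|_I)^{-m}}{R^2s^3}.
\]
The weights have integral $\approx1$ for fixed $m>2$. For $j\in I$ the angle between $v_j$ and $v_I$ is at most $s$, and $Rs^2\ge1$. It follows that
\begin{equation}\label{eq:geometry}
 [\zeta]_{I^+}\approx[\zeta]_I,\qquad|x|_I\lesssim|x|_j,\qquad|v_j-v_I|_I\lesssim R^{-1}.
\end{equation}
The second relation implies $w_j^{20}*w_I^{10}\lesssim w_I^{10}$.

Let $\tilde g_I$ be obtained from $g$ by a smooth multiplier adapted to the sector $\{|\zeta|\approx1,\ \operatorname{dist}(\arg\zeta,\delta I)\lesssim s\}$ and equal to one on the spectra of all $g_j$ with $j\in I$. At a fixed scale, these multipliers have boundedly overlapping supports and uniformly integrable kernels. Interpolation between $L^2$ and $L^\infty$ gives
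\begin{equation}\label{eq:l4}
 \sum_{I\text{ of scale }s}\|\tilde g_I\|_4^4\lesssim\|g\|_4^4 .
\end{equation}

\begin{lemma}[Local orthogonality]\label{lem:orth}
Pointwise, $\sum_{j\in I}|g_j|^2*w_I^{10}\lesssim|\tilde g_I|^2*w_I^{10}$.
\end{lemma}

\begin{proof}
We can write $g_j=\kappa_j*\tilde g_I$, where $|\kappa_j|\lesssim w_j^{20}$ and the spectra of the $\kappa_j$ overlap boundedly. Let $\kappa_j^*(x):=\overline{\kappa_j(-x)}$. The weight $Q:=(1+|x|_I^2)^5$ is a sum of squares of polynomials, and multiplication by a polynomial does not enlarge a spectrum. For Schwartz functions $h_j$, Plancherel's theorem therefore gives
\[
 \int\Big|\sum_{j\in I}\kappa_j^**h_j\Big|^2Q\lesssim\sum_{j\in I}\int|\kappa_j^**h_j|^2Q\lesssim\sum_{j\in I}\int|h_j|^2Q .
\]
The last step uses Young's inequality and $Q^{1/2}(x)\lesssim(1+|y|_j)^5Q^{1/2}(x-y)$. By duality, $\sum_{j\in I}\int|\kappa_j*F|^2Q^{-1}\lesssim\int|F|^2Q^{-1}$. Apply this to the translates of $\tilde g_I$.
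\end{proof}

\subsection{The overlap argument}

\begin{proof}[Proof of Lemma \ref{lem:kakeya}]
\emph{1. Transport along rays.} On the $j$th sector, write
\[
 x\cdot\zeta+t|\zeta|=(x+tv_j)\cdot\zeta+t(|\zeta|-\zeta\cdot v_j).
\]
In the coordinates $(\zeta\cdot v_j,\ \delta^{-1}\zeta\cdot v_j^\perp)$, all derivatives of the last term are $O(|t|/R)$. Integrating by parts, we see that $U(t)$ acts on $g_j$ by convolution with a kernel bounded by $C(1+|t|/R)^{20}w_j^{20}(x+tv_j)$.

Choose $W_j\approx w_j^{20}$ with spectrum in $\{[\zeta]_j\le1\}$, and $b(t)\approx(1+|t|)^{-30}$ with spectrum in $[-1,1]$. Both are obtained by convolving the given weight with a nonnegative band-limited Schwartz function. Put $F_j:=|g_j|^2*W_j$. By the Cauchy--Schwarz inequality and the decay of $a$,
\[
 \sum_j|u_j(x,t)|^2\lesssim\Phi(x,t):=b(t/R)\sum_jF_j(x+tv_j).
\]

\emph{2. Frequency decomposition.} Let $\eta$ be smooth, equal to one on $[0,1]$, and zero on $[2,\infty)$. Put $m_I(\zeta):=\eta([\zeta]_I)$ if $I$ is maximal, and $m_I(\zeta):=\eta([\zeta]_I)-\eta([\zeta]_{I^+})$ otherwise. The sum $\sum_{I\ni j}m_I$ telescopes to $\eta([\zeta]_j)$, which is one on the spectrum of $F_j$. Hence
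\[
 \Phi=\sum_I\Phi_I,\qquad\Phi_I(x,t):=b(t/R)\sum_{j\in I}(T_{m_I}F_j)(x+tv_j).
\]
If $I$ is not maximal, then by \eqref{eq:geometry} every point $(\zeta,\omega)$ in the spectrum of $\Phi_I$ satisfies
\begin{equation}\label{eq:support}
 [\zeta]_I\approx1,\qquad|\omega-\zeta\cdot v_I|\lesssim R^{-1}.
\end{equation}

\emph{3. Bounded overlap.} We show that a given point $(\zeta,\omega)$ satisfies \eqref{eq:support} for only boundedly many $I$.

First consider the intervals with $Rs^2|\zeta\cdot v_I|\ge c_0$. For these, $|\zeta|\approx(Rs^2)^{-1}$, which leaves $O(1)$ scales. The angle between $v_I$ and $\pm\zeta$ is $O(s)$, which leaves $O(1)$ intervals at each scale.

For the other intervals we have $Rs|\zeta\cdot v_I^\perp|\approx1$, and
\[
 |\zeta|^2-\omega^2=(\zeta\cdot v_I^\perp)^2+O\big(R^{-1}|\zeta\cdot v_I|+R^{-2}\big)\approx(Rs)^{-2},
\]
because the error term is $O(c_0)(Rs)^{-2}$ and $c_0$ is small. Again only $O(1)$ scales occur. Let $\alpha\in[0,\pi]$ be the angle between $\zeta$ and $v_I$. Then $|\zeta|\cos\alpha=\omega+O(R^{-1})$ and $|\zeta|\sin\alpha\approx(Rs)^{-1}$. Since
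\[
 |\cos\alpha-\cos\alpha'|\ge|\alpha-\alpha'|\min(\sin\alpha,\sin\alpha'),
\]
two such angles at the same scale differ by $O(s)$. This leaves $O(1)$ intervals.

\emph{4. Summation.} The kernel of $T_{m_I}$ is $O(w_I^{10})$. By \eqref{eq:geometry}, replacing $v_j$ by $v_I$ in the argument of $w_I^{10}$ costs a factor $O((1+|t|/R)^{10})$. Lemma \ref{lem:orth} then gives
\[
 |\Phi_I(x,t)|\lesssim(1+|t|/R)^{-20}\,\big(|\tilde g_I|^2*w_I^{10}\big)(x+tv_I),
\]
so that $\|\Phi_I\|_2^2\lesssim R\|\tilde g_I\|_4^4$. By Step 3, Plancherel's theorem, and \eqref{eq:l4},
\[
 \|\Phi\|_2^2\lesssim\sum_I\|\Phi_I\|_2^2\lesssim R\log R\,\|g\|_4^4 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} G.~Amirkhanyan, D.~Bilyk, and M.~T. Lacey. Dichotomy results for the $L^1$ norm of the discrepancy function. arXiv:1306.1761, 2013.

\bibitem{Be84} J.~Beck. Sums of distances between points on a sphere: an application of the theory of irregularities of distribution to discrete geometry. \emph{Mathematika}, 31:33--41, 1984.

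\bibitem{Be87} J.~Beck. Irregularities of distribution. I. \emph{Acta Math.}, 159:1--49, 1987.

\bibitem{BC} J.~Beck and W.~W.~L. Chen. Irregularities of point distribution relative to half-planes. I. \emph{Mathematika}, 40:102--126, 1993.

\bibitem{BB} D.~Bilyk and J.~S. Brauchart. On the lower bounds for the spherical cap discrepancy. arXiv:2502.15984, 2025.

\bibitem{BCCGT} L.~Brandolini, W.~W.~L. Chen, L.~Colzani, G.~Gigante, and G.~Travaglini. Discrepancy and numerical integration on metric measure spaces. \emph{J. Geom. Anal.}, 29:328--369, 2019.

\bibitem{Cor} A.~C\'ordoba. Geometric Fourier analysis. \emph{Ann. Inst. Fourier}, 32:215--226, 1982.

\bibitem{Fef} C.~Fefferman. A note on spherical summation multipliers. \emph{Israel J. Math.}, 15:44--52, 1973.

\bibitem{GWZ} L.~Guth, H.~Wang, and R.~Zhang. A sharp square function estimate for the cone in $\R^3$. \emph{Ann. of Math.}, 192:551--581, 2020.

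\bibitem{Hal} G.~Hal\'asz. On Roth's method in the theory of irregularities of point distributions. In \emph{Recent Progress in Analytic Number Theory}, vol.~2, pages 79--94. Academic Press, 1981.

\bibitem{KS} S.~Karlin and W.~J. Studden. \emph{Tchebycheff Systems: With Applications in Analysis and Statistics}. Interscience, 1966.

\bibitem{Moc} G.~Mockenhaupt. A note on the cone multiplier. \emph{Proc. Amer. Math. Soc.}, 117:145--152, 1993.

\bibitem{MSS} G.~Mockenhaupt, A.~Seeger, and C.~D. Sogge. Wave front sets, local smoothing and Bourgain's circular maximal theorem. \emph{Ann. of Math.}, 136:207--218, 1992.

\bibitem{Mon} H.~L. Montgomery. \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}. Amer. Math. Soc., 1994.

\bibitem{PV} F.~Planchon and L.~Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:261--290, 2009.

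\bibitem{Sch69} W.~M. Schmidt. Irregularities of distribution. IV. \emph{Invent. Math.}, 7:55--82, 1969.

\bibitem{Sch77} W.~M. Schmidt. Irregularities of distribution. X. In \emph{Number Theory and Algebra}, pages 311--329. Academic Press, 1977.

\bibitem{Skr} M.~M. Skriganov. Bounds for $L_p$-discrepancies of point distributions in compact metric measure spaces. arXiv:1802.01577, 2018.

\bibitem{Sog} C.~D. Sogge. Propagation of singularities and maximal functions in the plane. \emph{Invent. Math.}, 104:349--376, 1991.

\bibitem{TVV} T.~Tao, A.~Vargas, and L.~Vega. A bilinear approach to the restriction and Kakeya conjectures. \emph{J. Amer. Math. Soc.}, 11:967--1000, 1998.

\end{thebibliography}

\end{document}
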